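# Franke's filtration and Paley–Wiener theorems over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Franke's filtration theorem for all connected reductive groups over global function fields. The space of automorphic forms has a filtration whose graded pieces are derivatives of Eisenstein series from the discrete spectrum, modulo the functional equations. We deduce a Paley–Wiener theorem for compactly supported automorphic functions of any level. We also prove the function field analogue of Lapid's conjecture on the Harish-Chandra Schwartz space.

&nbsp;

Let $G$ be a connected reductive group over a global field $F$. For number fields, Franke [Fr, Theorem 14] constructed a filtration of the space $\mathcal A$ of automorphic forms whose graded pieces are induced from the discrete spectra of Levi subgroups. For function fields, Mœglin and Waldspurger [MW, Appendix II] showed that Laurent coefficients of cuspidal Eisenstein series span $\mathcal A$. This gives generators but not relations, and to our knowledge the filtration theorem has remained unproved in this case. We prove it here, with no restriction on the group, the level or the characteristic. From now on $F$ is a function field.

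To state the results, fix a level $K$. The pairs $y=(P,\sigma)$, where $\sigma$ is a twist of a discrete automorphic representation of the Levi subgroup of $P$, form a complex variety $Y$. The induced spaces $V_y$ form a vector bundle on $Y$. Let $D_y$ be the space of derivatives at $y$ of sections of $V$. Filter $\mathcal A$ by the norm $t$ of the dominant part of the exponents.

The main theorem (**3.3**) says that principal values of Eisenstein series induce an isomorphism
$$\Big(\bigoplus_{\operatorname{Re}y\ \text{dominant},\ |\operatorname{Re}y|=t}D_y\Big)\Big/\big(\text{functional equations}\big)\ \simeq\ (\mathcal A^{\le t}/\mathcal A^{<t})^K .$$

Pairing a compactly supported function $f$ on $G(F)\backslash G(\mathbb A)/K$ with Eisenstein series gives a rational section $\hat f$ of $V^*$. The second theorem (**4.3**) describes these transforms. We order the components of $Y$ by their distance from temperedness at one place. If $\hat f$ vanishes on the components beyond a given distance, then on the components at that distance it has no pole in the closed positive chamber. Regularity there and the functional equations are the only conditions that it satisfies on these components.

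The third theorem (**5.3**) says that $f\mapsto\hat f$ identifies the Harish-Chandra Schwartz space with the smooth sections on the unitary axis that satisfy the functional equations. Over number fields such a description was conjectured by Lapid [La], who proved a cuspidal version under hypotheses known for $\mathrm{GL}_n$. See also [De] for wave packets.

The filtration by dominant parts and the use of principal values are Franke's ideas. We replace his homological study of weighted $L^2$-spaces by an argument with Hecke operators (**3.1**). It refines the principle that an eigenfunction of polynomial growth belongs to the spectrum ([Sh], [Be]). The shape of **4.3** recalls the stratification of Schneider and Zink for $p$-adic groups [SZ]. Our main inputs are the spectral decomposition of Langlands and Morris and the results of [BL] on general Eisenstein series.

&nbsp;

**1. Notation and recollections:**

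**1.1.** Fix a minimal parabolic subgroup $P_0=M_0U_0$ and a maximal compact subgroup $\mathbf K$ of $G(\mathbb A)$ in good position. All parabolic subgroups $P=MU$ are standard. Let $A_P$ be the split centre of $M$, put $\mathfrak a_P^*=X^*(M)\otimes\mathbb R\subset\mathfrak a_0^*$, and let $H_P:G(\mathbb A)\to\mathfrak a_P$ be the usual map. Its image is a lattice.

The characters of this lattice form a complex torus $X_P$. We view $\chi\in X_P$ as a function on $G(\mathbb A)$, with $|\chi|=e^{\langle\operatorname{Re}\chi,H_P\rangle}$. Let $\Delta$ and $W$ be the simple roots and the Weyl group of $G$, and $\Delta^P$ and $W^P$ those of $M$.

The space $\mathfrak a_0^*$ is contained in $X^*(T)\otimes\mathbb R$, for a maximal torus $T$ of $M_0$ over $\bar F$. Fix on the latter a scalar product invariant under the absolute Weyl group. Let $\lambda_P$ be the orthogonal projection of $\lambda\in\mathfrak a_0^*$ to $\mathfrak a_P^*$. Put
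$$C=\{\lambda\in\mathfrak a_0^*:(\lambda,\alpha)\ge0\ \text{for all }\alpha\in\Delta\},\qquad C_P^-=-\sum_{\alpha\in\Delta^P}\mathbb R_{\ge0}\,\alpha,\qquad C^-=C_G^- .$$
For $\mu\in C$, define $P(\mu)$ by $\Delta^{P(\mu)}=\{\alpha\in\Delta:(\mu,\alpha)=0\}$. The stabilizer of $\mu$ in $W$ is $W^{P(\mu)}$.

Let $\lambda^+$ be the point of $C$ nearest to $\lambda$. As $C^-$ is the polar cone of $C$, we have:

(1.1.1) For $\mu\in C$, one has $\lambda^+=\mu$ if and only if $\lambda\in\mu+C^-_{P(\mu)}$. Moreover $(\lambda,\xi)\le(\lambda^+,\xi)$ for $\xi\in C$, with equality for $\xi=\lambda^+$.

(1.1.2) The projection to $\mathfrak a_P^*$ preserves $C$. Hence $\lambda\in\mathfrak a_P^*$ implies $\lambda^+\in\mathfrak a_P^*$.

**1.2.** Let $\mathcal A_P$ be the space of automorphic forms on $U(\mathbb A)M(F)\backslash G(\mathbb A)$ [MW, I.2.17]. Put $\mathcal A=\mathcal A_G$ and $[G]=G(F)\backslash G(\mathbb A)$.

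For $\varphi\in\mathcal A_P$ and $Q\subset P$, the constant term $\varphi_Q$ is finite under left translations by $A_Q(\mathbb A)$, which we normalize by $\delta_Q^{-1/2}$. Grouping the generalized eigencharacters by their real parts gives
$$\varphi_Q=\sum_{\lambda\in\mathfrak a_Q^*}\varphi_{Q,\lambda}.$$
We call $(Q,\lambda)$, or simply $\lambda$, an *exponent* of $\varphi$ if $\varphi_{Q,\lambda}\ne0$. For $Q\subset R\subset P$,
$$(\varphi_{R,\mu})_Q=\sum_{\lambda_R=\mu}\varphi_{Q,\lambda}.\tag{1.2.1}$$
By [MW, I.3.4], the exponents are the projections of the cuspidal exponents. A form $\varphi\in\mathcal A$ is called *tempered* if its exponents lie in $C^-$.

**1.3.** Choose a closed embedding of $G$ in some $\mathrm{SL}_n$ and put
$$\|g\|=\prod_v\max_{i,j}|g_{ij}|_v,\qquad \ell(g)=1+\inf_{\gamma\in G(F),\,k\in\mathbf K}\log\|\gamma gk\| .$$
The function $\ell$ is proper on $[G]$. It has the following standard properties (cf. [MW, I.2.2]).

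(1.3.1) $\ell(gx)\le\ell(g)+O(1)$ for $x$ in a fixed compact set.

(1.3.2) $\langle\xi,H_{P_0}(\gamma g)\rangle\le c\,|\xi|\,\ell(g)$ for all $\xi\in C$ and $\gamma\in G(F)$, with a fixed constant $c$.

On a Siegel set, (1.3.2) gives $|H_{P_0}|\ll\ell$. By [MW, I.4.1], a tempered form is bounded there by a multiple of $\delta_{P_0}^{1/2}(1+|H_{P_0}|)^n$ for some $n$. Therefore:

(1.3.3) If $\varphi$ is tempered, then $\ell^{-N}\varphi\in L^2([G])$ for some $N$.

**1.4.** Fix an open subgroup $K\subset\mathbf K$. Consider pairs $y=(P,\sigma)$, where $\sigma$ is the twist by an element of $X_P$ of an irreducible representation in the discrete spectrum of $M$ with unitary central character. Let $V_y\subset\mathcal A_P^K$ be the space of $K$-invariants in the normalized induction of the $\sigma$-isotypic part of the twisted discrete spectrum. Let $Y$ be the set of $y$ with $V_y\neq0$.

Each $V_y$ has finite dimension, and $Y$ is a finite union of orbits of the tori $X_P$, with finite stabilizers [LL, Ch. 7]. So $Y$ is a smooth affine variety. The maps $V_y\to V_{y\chi}$, $\psi\mapsto\psi\chi$, make $V$ an algebraic vector bundle on it.

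Let $\operatorname{Re}y\in\mathfrak a_P^*$ be the real part of the central character, and put
$$Y_0=\{y:\operatorname{Re}y=0\},\qquad Y_+=\{y:\operatorname{Re}y\in C\}.$$
The set $Y_0$ is compact. Langlands' criterion [MW, I.4.11] gives:

(1.4.1) Every exponent $(Q,\lambda)$ of $\psi\in V_y$ has the form $\lambda=\operatorname{Re}y-\sum_{\alpha\in\Delta^P\setminus\Delta^Q}x_\alpha\alpha_Q$ with all $x_\alpha>0$. In particular $\lambda\in\operatorname{Re}y+C_P^-$.

The sets $\Omega(P,P')=\{w\in W:w\Delta^P=\Delta^{P'}\}$ form a finite groupoid $\Omega$ acting on $Y$. Every orbit meets $Y_+$. Denote by $E^Q$ the Eisenstein series from $P$ to $Q\supset P$, put $E=E^G$, and let $M(w)$ be the standard intertwining operator.

By [BL, Theorem 2.3], $E^Q(\psi\chi)(g)$ is rational in $\chi$, with a denominator independent of $g$. The operator $M(w):V_y\to V_{wy}$ is rational in $y$, and
$$E\circ M(w)=E,\qquad M(w'w)=M(w')M(w).$$
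For $\Psi\in\mathcal A_P$ and $\operatorname{Re}\chi$ sufficiently dominant, one has [BL, §6]
$$E(\Psi\chi)_Q=\sum_wE^Q\big(M(w)(\Psi_{P_w}\chi)\big).\tag{1.4.2}$$
Here $w$ runs over the elements of $W$ with $w\Delta^P>0$ and $w^{-1}\Delta^Q>0$, and $P_w\subset P$ is the standard parabolic subgroup with Levi factor $M\cap w^{-1}M_Qw$. It satisfies $\Delta^{P_w}=\Delta^P\cap w^{-1}\Delta^Q$.

Put $S=C_c([G]/K)$ and $\langle f,\varphi\rangle=\int_{[G]}f\varphi$. For $f\in S$, define a rational section of $V^*$ by
$$\hat f(y)(\psi)=\langle f,E(\psi)\rangle .$$
Call a section $s$ *invariant* if $s(wy)\circ M(w)=s(y)$ for all $w$. Thus $\hat f$ is invariant. The spectral decomposition ([Mo], [MW, VI.2], [LL, Ch. 7]) reads:

(1.4.3) $E$ and the $M(w)$ are regular on $Y_0$, and the $M(w)$ are unitary there. For suitable invariant measures on the components of $Y_0$, the map $f\mapsto\hat f$ extends to an isometry from $L^2([G]/K)$ onto the invariant $L^2$-sections of $V^*$ over $Y_0$.

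Applying this to the Levi subgroup of $Q$ and twisting, we obtain:

(1.4.4) If $P\subset Q$ and $\operatorname{Re}y\in\mathfrak a_Q^*$, then $E^Q$ and the $M(w)$ with $w\in W^Q$ are regular at $y$.

**1.5.** Put $D_y=\mathbb C[\mathfrak a_P]\otimes V_y$, and map $p\otimes\psi$ to $p(H_P)\psi\in\mathcal A_P^K$. For fixed $P$, this embeds $\bigoplus_yD_y$ in $\mathcal A_P^K$. Indeed, suppose $\sum p_i(H_P)\psi_i=0$, where the $\psi_i$ are taken from bases of the $V_y$. Translations by $A_P(\mathbb A)$ separate the central characters. For each of them, they then give $\sum p_i(H_P+X)\psi_i=0$ for $X$ in a lattice, hence for all $X$. So $\sum p_i(X)\psi_i=0$ for all $X$, and the $p_i$ vanish. Property (1.4.1) holds for the elements of $D_y$.

Let $\partial_p$ be the invariant differential operator on $X_P$ with $\partial_p\chi=p(H_P)\chi$. For a section $s$ of $V^*$ holomorphic near $y$, set
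$$\langle s,p(H_P)\psi\rangle=\partial_p\big[s(y\chi)(\psi\chi)\big]_{\chi=1}.$$
This identifies $D_y$ with the linear forms in $s$ that depend only on a finite jet at $y$.

By Leibniz' rule, the derivatives at $y$ of any holomorphic section of $V$ lie in $D_y$, and the pairing commutes with differentiation. So $E^Q$ and $M(w)$ extend to $D_y$ when they are regular at $y$. The functional equations persist. For $\Psi\in D_y$ and invariant $s$,
$$\langle f,E(\Psi)\rangle=\langle\hat f,\Psi\rangle,\qquad\langle s,M(w)\Psi\rangle=\langle s,\Psi\rangle,\tag{1.5.1}$$
whenever the operators and sections involved are regular.

For $\mu\in C$, put $D(\mu)=\bigoplus_{\operatorname{Re}y=\mu}D_y$. All $P$ occurring here are contained in $P(\mu)$. By (1.4.4), the arrows of $\Omega$ that fix $\mu$ act on $D(\mu)$. Let $\bar D(\mu)$ be the quotient by the span of the corresponding elements $\Psi-M(w)\Psi$. By averaging, each class has a representative $(\Psi_P)_P$ that is *invariant*, meaning that $M(w)\Psi_P=\Psi_{P'}$ for all these arrows.

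**1.6.** Choose a place $v$ at which $G$ splits, outside a sufficiently large finite set. Then $K=K_vK^v$, and $K_v$ meets every standard Levi subgroup in a hyperspecial subgroup. Let $\mathcal H$ be the spherical Hecke algebra at $v$.

The space $\mathcal A^K$ consists of the $\mathcal H$-finite functions on $[G]/K$ [BJ, §5]. It is the direct sum of its generalized eigenspaces $\mathcal A_{\mathfrak m}$, indexed by the maximal ideals of $\mathcal H$.

The algebra $\mathcal H$ acts on $V_y$ by a character $\theta(y)$. By the Satake isomorphism, $\theta:Y\to\operatorname{Spec}\mathcal H$ is a finite $\Omega$-invariant morphism. We write $h(y)$ for $\theta(y)(h)$. On $Y_0$ we have $h^*(y)=\overline{h(y)}$. Let $\mathcal H$ act on $S$ by transposition, $\langle fh,\varphi\rangle=\langle f,h\varphi\rangle$. Then $\widehat{fh}(y)=h(y)\hat f(y)$.

Let $|\mathfrak m|$ be the norm of the real part of the Satake parameter of $\mathfrak m$, viewed in $X^*(T)\otimes\mathbb R$. If $\sigma$ has unitary central character, the real part of the parameter of $\sigma_v$ lies in the span of the absolute roots of $M$. It is thus orthogonal to $\mathfrak a_P^*$. Consequently
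$$|\theta(y)|^2=r(y)^2+|\operatorname{Re}y|^2,\tag{1.6.1}$$
where $r\ge0$ is $\Omega$-invariant and constant on each component of $Y$.

&nbsp;

**2.** We first define the filtration and compute the leading terms of the Laurent coefficients of Eisenstein series.

For $t\ge0$, let $\mathcal A^{\le t}$ be the space of forms all of whose exponents satisfy $|\lambda^+|\le t$. Define $\mathcal A^{<t}$ in the same way. These spaces are stable under $G(\mathbb A)$. One has $\mathcal A^{<0}=0$, and $\mathcal A^{\le0}$ is the space of tempered forms.

For $\mu\in C$, let $\mathcal T(\mu)$ be the space of forms in $\mathcal A_{P(\mu)}$ with exponents in $\mu+C^-_{P(\mu)}$. Put $c_\mu(\varphi)=\varphi_{P(\mu),\mu}$.

**2.1 Lemma:** *The maps $c_\mu$ induce a $G(\mathbb A)$-equivariant injection*
$$c:\mathcal A^{\le t}/\mathcal A^{<t}\longrightarrow\bigoplus_{\mu\in C,\ |\mu|=t}\mathcal T(\mu).$$

*Proof:* Let $\varphi\in\mathcal A^{\le t}$ and $|\mu|=t$. By (1.2.1), an exponent $\lambda$ of $c_\mu(\varphi)$ is an exponent of $\varphi$ with $\lambda_{P(\mu)}=\mu$. So $t^2=(\lambda,\mu)\le(\lambda^+,\mu)$. As $|\lambda^+|\le t$, this forces $\lambda^+=\mu$. By (1.1.1), $c_\mu(\varphi)\in\mathcal T(\mu)$. Clearly $c_\mu$ vanishes on $\mathcal A^{<t}$.

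If $\varphi\notin\mathcal A^{<t}$, it has an exponent $(Q,\lambda)$ such that $\mu=\lambda^+$ has norm $t$. Then $Q\subset P(\mu)$ by (1.1.2), and $\lambda_{P(\mu)}=\mu$ by (1.1.1). Hence $c_\mu(\varphi)\ne0$ by (1.2.1). $\square$

**2.2 Lemma:** *Let $\mu\in C\cap\mathfrak a_P^*$, $\lambda\in\mu+C_P^-$, and $w\in W$ with $w\Delta^P>0$. Let $Q$ be any standard parabolic subgroup, and put $\nu=(w\lambda)_Q$. Then $|\nu^+|\le|\mu|$. If moreover $\nu\in C$ and $|\nu|=|\mu|$, then $\nu=\mu=w\mu$.*

*Proof:* We have $w\lambda-w\mu\in C^-$. So for $\xi\in C$, (1.1.2) gives
$$(\nu,\xi)=(w\lambda,\xi_Q)\le(w\mu,\xi_Q)\le|\mu|\,|\xi|.$$
Taking $\xi=\nu^+$ proves the first assertion. In the second case, taking $\xi=\nu$ gives $w\mu=\nu$. As $\mu$ and $\nu$ are both dominant, they are equal. $\square$

An *arc at $y$* is a holomorphic germ $\epsilon\mapsto\chi(\epsilon)\in X_P$ with $\chi(0)=1$, on which a common denominator of the $E(\psi\chi)$, $\psi\in V_y$, is not identically zero. For $\Psi\in D_y$, we expand pointwise:
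$$E(\Psi\chi(\epsilon))=\sum_{j\ge j_0}E_j(\Psi)\,\epsilon^j .$$
The coefficient $E_0(\Psi)$ is the *principal value* along the arc.

**2.3 Lemma:** *(i) All $E_j(\Psi)$ belong to $\mathcal A_{\theta(y)}$.*

*(ii) Let $u(\chi)$ be the sum of the terms of (1.4.2) indexed by a subset $I$, and suppose that the other terms are regular at $\chi=1$. Then every character of $A_Q(\mathbb A)$ occurring in a Laurent coefficient of $u(\chi(\epsilon))$ has real part $(w\lambda)_Q$, for some $w\in I$ and some exponent $(P_w,\lambda)$ of $\Psi$.*

*Proof:* Suppose that $(\sum_{i\ge0}B_i\epsilon^i)(\sum_{j\ge j_0}u_j\epsilon^j)=0$, with commuting operators $B_i$. Induction on $j$ shows that $B_0^{j-j_0+1}u_j=0$.

For (i), apply this to the operators $(h-h(y\chi))^n$, $h\in\mathcal H$. They kill $E(\Psi\chi)$ when $n$ exceeds the polynomial degree of $\Psi$.

For (ii), there are finitely many pairs $(w_i,\omega_i)$, with $w_i\in I$ and $\omega_i$ a character of $A_Q(\mathbb A)$ whose real part is of the stated form, such that
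$$\prod_i\big(a-\omega_i(a)\chi(w_i^{-1}aw_i)\big)^n\,u(\chi)=0\qquad(a\in A_Q(\mathbb A))$$
for large $n$. This holds in the domain of convergence, hence identically. A character $\omega$ occurring in a Laurent coefficient therefore satisfies $\prod_i(\omega(a)-\omega_i(a))=0$ for all $a$. So the polynomial $\prod_i\langle\operatorname{Re}\omega-\operatorname{Re}\omega_i,\cdot\rangle$ vanishes on a lattice of $\mathfrak a_Q$, and one of its factors is zero. $\square$

**2.4 Proposition:** *Let $y\in Y_+$, $\mu=\operatorname{Re}y$, $t=|\mu|$ and $\Psi\in D_y$. Along any arc at $y$, all $E_j(\Psi)$ lie in $\mathcal A^{\le t}$, and those with $j<0$ lie in $\mathcal A^{<t}$. Moreover*
$$c_\mu(E_0(\Psi))=E^{P(\mu)}(\Psi),$$
*and $c_{\mu'}(E_0(\Psi))=0$ for every other $\mu'\in C$ of norm $t$.*

*Proof:* The first assertion follows from (1.4.1), **2.2** and **2.3**, with $I$ the whole index set.

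Let $\mu'\in C$ have norm $t$, and take $Q=P(\mu')$. By **2.2**, the equality $(w\lambda)_Q=\mu'$ requires $\mu'=\mu$ and $w\in W^Q$. As $w^{-1}\Delta^Q>0$, it then requires $w=1$. So $c_{\mu'}(E_j(\Psi))=0$ if $\mu'\ne\mu$.

If $\mu'=\mu$, the term $w=1$ is $E^{Q}(\Psi\chi)$, which is regular at $\chi=1$ by (1.4.4). Apply **2.3** to the other terms. It shows that $c_\mu(E_j(\Psi))$ is the coefficient of $\epsilon^j$ in $E^Q(\Psi\chi(\epsilon))$. This coefficient is $E^Q(\Psi)$ for $j=0$ and vanishes for $j<0$. We conclude by **2.1**. $\square$

&nbsp;

**3.** We now describe the tempered forms. Together with section 2, this will give the filtration theorem.

**3.1 Lemma:** *Every tempered form $\varphi\in\mathcal A^K$ equals $E(\Psi)$ for some $\Psi\in D(0)$.*

*Proof:* We may assume that $\mathfrak m^k\varphi=0$ for a maximal ideal $\mathfrak m$. Let $h_1,\dots,h_a$ generate $\mathfrak m^k$, and put $h=\sum h_i^*h_i$. Then $h\varphi=0$. After rescaling, $0\le h(y)\le1$ on $Y_0$. The zero set of $h$ on $Y_0$ is the finite set $Z=Y_0\cap\theta^{-1}(\mathfrak m)$.

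Since $\theta$ is finite, the functions $h_i$ generate, at each $y_0\in Z$, an ideal containing a power of the maximal ideal. So $h(y)\gg\operatorname{dist}(y,y_0)^b$ on $Y_0$ near $y_0$, for some integer $b$.

Take $N$ as in (1.3.3), and put $m=N+1$. Let $f\in S$ be such that $\hat f$ vanishes to order $bm$ at the points of $Z$. Then $\|\hat f(y)\|\ll h(y)^m$ on $Y_0$. Put $f_n=f(1-h)^n$. By (1.4.3),
$$\|f_n\|_2\ll\sup_{0\le x\le1}x^m(1-x)^n\ll n^{-m}.$$
By (1.3.1), $\ell=O(n)$ on the support of $f_n$. As $(1-h)^n\varphi=\varphi$, we get
$$|\langle f,\varphi\rangle|=|\langle f_n,\varphi\rangle|\le\|\ell^Nf_n\|_2\,\|\ell^{-N}\varphi\|_2\ll n^{-1}.$$
Hence $\langle f,\varphi\rangle=0$.

So the linear form $f\mapsto\langle f,\varphi\rangle$ on $S$ depends only on a finite jet of $\hat f$ along $Z$. By **1.5**, it equals $\langle\hat f,\Psi\rangle=\langle f,E(\Psi)\rangle$ for some $\Psi\in\bigoplus_{y\in Z}D_y$. $\square$

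**3.2 Lemma:** *If $\Psi=(\Psi_P)\in D(0)$ is invariant and $E(\Psi)=0$, then $\Psi=0$.*

*Proof:* Suppose not. Choose $Q$ with $\Psi_Q\ne0$ and $|\Delta^Q|$ minimal. Let $P$ satisfy $\Psi_P\ne0$, and consider the term $w$ of (1.4.2) for $\Psi_P$. By (1.4.1), an exponent $(P_w,\lambda)$ of $\Psi_P$ satisfies
$$(w\lambda)_Q=-\sum_{\alpha\in\Delta^P\setminus\Delta^{P_w}}x_\alpha(w\alpha)_Q,\qquad x_\alpha>0 .$$
The roots $w\alpha$ are positive, so this sum vanishes only if they are all roots of $M_Q$. In that case $wMw^{-1}\subset M_Q$, so $P_w=P$ and $w\Delta^P\subset\Delta^Q$. By minimality, $w\in\Omega(P,Q)$.

The terms with $w\in\Omega(P,Q)$ are $M(w)(\Psi_P\chi)$, and they are regular at $\chi=1$. Applying **2.3** to the other terms gives
$$0=E(\Psi)_{Q,0}=\sum_P\sum_{w\in\Omega(P,Q)}M(w)\Psi_P .$$
By invariance, the right side is a positive multiple of $\Psi_Q$. This contradicts the injectivity noted in **1.5**. $\square$

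**3.3 Theorem:** *Let $G$ be a connected reductive group over a global function field, and let $t\ge0$. For $\mu\in C$ of norm $t$ and $\Psi\in D(\mu)$, the class of $E_0(\Psi)$ modulo $\mathcal A^{<t}$ does not depend on the choice of arcs. The principal values induce an isomorphism*
$$\bigoplus_{\mu\in C,\ |\mu|=t}\bar D(\mu)\ \xrightarrow{\ \sim\ }\ (\mathcal A^{\le t}/\mathcal A^{<t})^K .$$
*In the limit over $K$, it is $G(\mathbb A)$-equivariant.*

*Proof:* By **2.4**, $E$ maps $D(0)$ to tempered forms. By **3.1** and **3.2**, it induces an isomorphism from $\bar D(0)$ onto the tempered forms of level $K$. This holds for every group and every level.

Let $\mu\in C$ and $Q=P(\mu)$. Apply the preceding result to $M_Q$, pass to the limit over levels, twist by $e^{\langle\mu,H_Q\rangle}$, and induce from $Q(\mathbb A)$ to $G(\mathbb A)$. The tempered forms of $M_Q$ give $\mathcal T(\mu)$. The space $D(0)$ of $M_Q$ gives a representation whose $K$-invariants are $D(\mu)$. The Eisenstein series and intertwining operators of $M_Q$ give $E^Q$ and the $M(w)$, $w\in W^Q$. Induction and passage to $K$-invariants are exact, so
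$$E^{P(\mu)}:\bar D(\mu)\xrightarrow{\ \sim\ }\mathcal T(\mu)^K .$$

By **2.4**, $c\circ E_0$ is the direct sum of these maps. By **2.1**, $c$ is injective. So $E_0$ is well defined on the quotients, independent of the arcs, and bijective. It is equivariant because $c$ and the $E^{P(\mu)}$ are. $\square$

**3.4 Corollary:** *The filtration induced on each $\mathcal A_{\mathfrak m}$ is finite. The space $\mathcal A_{\mathfrak m}\cap\mathcal A^{<t}$ is spanned by the $E_0(\Psi)$, with $\Psi\in D_y$, $y\in Y_+$, $\theta(y)=\mathfrak m$ and $|\operatorname{Re}y|<t$.*

*Proof:* By **2.3**(i) and the theorem, the jumps on $\mathcal A_{\mathfrak m}$ occur among the numbers $|\operatorname{Re}y|$, with $y$ in the finite set $Y_+\cap\theta^{-1}(\mathfrak m)$. The second assertion follows by induction on the jumps. $\square$

&nbsp;

**4.** In this section we dualize the filtration and describe the compactly supported functions.

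Let $Y^r$ be the union of the components of $Y$ on which $r(y)=r$. Put
$$S_r=\{f\in S:\hat f=0\text{ on }Y^{r'}\text{ for all }r'>r\},\qquad S_{<r}=\bigcup_{r'<r}S_{r'} .$$
This is a finite increasing filtration of $S$ by $\mathcal H$-modules. It starts at $0$ by (1.4.3).

Let $\mathcal P_r$ be the $\mathcal H$-module of invariant rational sections of $V^*$ over $Y^r$ that are regular at every point of $Y^r\cap Y_+$. We write $Y_+^r(\mathfrak m)$ for the finite set $Y^r\cap Y_+\cap\theta^{-1}(\mathfrak m)$.

**4.1 Lemma:** *If $f\in S_r$, then $\hat f|_{Y^r}\in\mathcal P_r$. For $y\in Y^r\cap Y_+$ and $\Psi\in D_y$, one has $\langle f,E_0(\Psi)\rangle=\langle\hat f,\Psi\rangle$.*

*Proof:* Put $\mathfrak m=\theta(y)$ and $t=|\operatorname{Re}y|$. By (1.6.1), the points $y'$ above $\mathfrak m$ with $|\operatorname{Re}y'|<t$ have $r(y')>r$. So, by **3.4**, $f$ is orthogonal to $\mathcal A_{\mathfrak m}\cap\mathcal A^{<t}$. Let $\psi\in V_y$. By **2.4**, the rational function $u(\chi)=\langle f,E(\psi\chi)\rangle$ is then holomorphic along every arc at $y$.

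Suppose that $u$ is not regular at $1$. Write $u=a/b$, with coprime germs and $b(1)=0$. Choose a holomorphic curve through $1$, possibly constant, which lies in $\{b=0\}$ and on which $a$ is not identically zero. In local coordinates, add to it $\epsilon^n\eta$, with $n$ large and $\eta$ generic. This gives an arc at $y$. Along it, the order of $a$ is unchanged and the order of $b$ is at least $n$. So $u$ has a pole along this arc, a contradiction.

The formula follows by differentiating $u$ at $\chi=1$. $\square$

Fix $\mathfrak m$. Let $Y'$ be the union of the components of $Y^r$ that meet $\theta^{-1}(\mathfrak m)$. Let $\mathcal F_r$ be the space of invariant rational sections of $V^*$ over $Y'$ that are regular on $Y^r_+(\mathfrak m)$. It is a module over the local ring $\mathcal H_{\mathfrak m}$. Some element of $\mathcal H\setminus\mathfrak m$ vanishes on $Y^r\setminus Y'$, so restriction embeds $(\mathcal P_r)_{\mathfrak m}$ in $\mathcal F_r$.

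**4.2 Lemma:** *The module $\mathcal F_r$ is finitely generated. Every linear form on it that is killed by a power of $\mathfrak m$ equals $\langle\cdot,\Psi\rangle$, for some $\Psi\in\bigoplus_{y\in Y_+^r(\mathfrak m)}D_y$.*

*Proof:* Let $\Gamma$ be the module of all rational sections over $Y'$ that are regular at every point above $\mathfrak m$. It is finitely generated, because $\theta$ is finite. Choose a regular function $d$ on $Y'$, nonzero on each component, such that all $d\,M(w)$ are regular.

Any point of $Y'$ above $\mathfrak m$ is carried into $Y_+^r(\mathfrak m)$ by some $w$. So the identity $s(y)=s(wy)\circ M(w)$ shows that multiplication by $d$ embeds $\mathcal F_r$ in $\Gamma$. This proves the first assertion.

The same identity shows that, if $s$ vanishes to order $n$ on $Y^r_+(\mathfrak m)$, then $ds$ vanishes to order $n$ at all points above $\mathfrak m$. Given $k$, the Artin–Rees lemma provides $k'$ with $\mathfrak m^{k'}\Gamma\cap d\mathcal F_r\subset\mathfrak m^kd\mathcal F_r$. For large $n$ we have $ds\in\mathfrak m^{k'}\Gamma$, and so $s\in\mathfrak m^k\mathcal F_r$. A linear form killed by $\mathfrak m^k$ therefore depends only on a finite jet along $Y^r_+(\mathfrak m)$. $\square$

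**4.3 Theorem:** *For every $r$, the map $f\mapsto\hat f|_{Y^r}$ induces an isomorphism of $\mathcal H$-modules $S_r/S_{<r}\simeq\mathcal P_r$.*

*Proof:* By **4.1**, the map is well defined. It is injective by the definition of $S_{<r}$. Let $N_r$ be its image. As $(N_r)_{\mathfrak m}\subset(\mathcal P_r)_{\mathfrak m}\subset\mathcal F_r$, it suffices to show that $(N_r)_{\mathfrak m}=\mathcal F_r$ for every $\mathfrak m$. We fix $\mathfrak m$ and use descending induction on $r$.

By **4.2** and Nakayama's lemma, it is enough to prove the following statement.

$(*)$ *If $\Psi\in\bigoplus_{y\in Y^r_+(\mathfrak m)}D_y$ is orthogonal to $N_r$, then its class in $\bigoplus_\mu\bar D(\mu)$ is zero.*

Indeed, such a $\Psi$ is then orthogonal to all of $\mathcal F_r$, by (1.5.1).

By (1.6.1), the points of $Y^r_+(\mathfrak m)$ have the same value $t$ of $|\operatorname{Re}y|$. The form $\varphi=E_0(\Psi)\in\mathcal A_{\mathfrak m}$ is orthogonal to $S_r$, by **4.1**. If $S_r=S$, then $\varphi=0$.

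Otherwise let $r'$ be the next value of the function $r$. On $S_{r'}$, the form $\varphi$ factors through $N_{r'}$. Being killed by a power of $\mathfrak m$, it extends to $(N_{r'})_{\mathfrak m}$, which equals $\mathcal F_{r'}$ by induction. By **4.2** and **4.1**, there is $\Psi'\in\bigoplus_{y\in Y_+^{r'}(\mathfrak m)}D_y$ such that $\varphi-E_0(\Psi')$ is orthogonal to $S_{r'}$. By (1.6.1) and **2.4**, $E_0(\Psi')\in\mathcal A^{<t}$.

Repeating this step, we reach a form orthogonal to $S$, which must be zero. So in all cases $E_0(\Psi)\in\mathcal A^{<t}$, and $(*)$ follows from **3.3**. $\square$

**4.4 Corollary:** *The completion of $S_r/S_{<r}$ at $\mathfrak m$ is the module of invariant formal sections of $V^*$ along $Y^r_+(\mathfrak m)$. In particular, it is a finite direct sum of Cohen–Macaulay modules.*

*Proof:* By **4.2**, $(*)$ and (1.5.1), its continuous dual is the quotient of $\bigoplus_{y\in Y_+^r(\mathfrak m)}D_y$ by the functional equations. This gives the first assertion. For each $\Omega$-orbit, averaging shows that the invariant formal sections are a direct summand of all formal sections. The latter are free over regular local rings of the same dimension, which are finite over the completion of $\mathcal H$. $\square$

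&nbsp;

**5.** Finally we treat the Harish-Chandra Schwartz space. At level $K$ it is the Fréchet space
$$\mathcal C=\{f:[G]/K\to\mathbb C\ :\ \|\ell^Nf\|_2<\infty\text{ for all }N\}.$$
Let $\mathcal E$ be the Fréchet space of smooth invariant sections of $V^*$ over $Y_0$. We use two facts on smooth functions.

(5.0.1) On a compact torus, multiplication by a nonzero real analytic function $d$ is injective with closed image in $C^\infty$ (Łojasiewicz; see [Ma, Ch. VI]). So for each $k$ there is $m$ with $\|u\|_{C^k}\ll\|du\|_{C^m}$.

(5.0.2) Let $R\to R'$ be the homomorphism of rings of smooth germs induced by a smooth map germ. A finitely generated $R'$-module $\Gamma$ is finitely generated over $R$ if $\Gamma/\mathfrak m_R\Gamma$ has finite dimension (Malgrange's preparation theorem [Ma, Ch. V]).

**5.1 Lemma:** *The map $f\mapsto\hat f$ sends $\mathcal C$ continuously into $\mathcal E$.*

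*Proof:* Fix $y=(P,\sigma)\in Y_0$ and $\psi\in V_y$. For $f\in S$, put $u_f(\chi)=\langle f,E(\psi\chi)\rangle$. Choose a nonzero Laurent polynomial $d$ on $X_P$ that clears the denominators of $E(\psi\chi)$ and of all $M(w)(\psi\chi)$. Then $du_f=\sum_Ha_H\chi(H)$ is a Laurent polynomial.

Suppose that $f$ is supported in $\{\ell\le n\}$. We claim that $a_H\ne0$ implies $|H|\ll n$, with a constant independent of $f$. We may assume $\mathfrak a_P\ne0$. Let $\xi\in\mathfrak a_P^*$ be a regular unit vector, and choose $w\in\Omega(P,P')$ such that $w\xi$ is dominant. With a basis $(\psi_i)$ of $V_{wy}$ and fixed Laurent polynomials $m_i$, the functional equation gives
$$d(\chi)u_f(\chi)=\sum_im_i(\chi)\,\langle f,E(\psi_i\cdot w\chi)\rangle .$$
For $\operatorname{Re}\chi=\tau_0\xi$ with $\tau_0$ large, these Eisenstein series converge absolutely. For $\operatorname{Re}\chi=\tau\xi$ with $\tau\ge\tau_0$, compare them term by term with the series at $\tau_0$, using (1.3.2). This gives
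$$|d(\chi)u_f(\chi)|\le B(f,\xi)\,e^{c'n\tau},$$
where $c'$ is independent of $f$ and $\xi$. Taking Fourier coefficients and letting $\tau\to\infty$, we get $\langle\xi,H\rangle\le c'n$ whenever $a_H\neq0$. As regular vectors are dense, the claim follows.

Put $e=\dim\mathfrak a_P$. On the unitary torus, (5.0.1), the claim and (1.4.3) now give
$$\|u_f\|_{C^k}\ll\|du_f\|_{C^m}\ll n^{m+e}\|du_f\|_{L^2}\ll n^{m+e}\|f\|_2 .$$
Decompose a general $f\in\mathcal C$ along the shells $n-1<\ell\le n$. Summing, we obtain $\|u_f\|_{C^k}\ll\|\ell^{m+e+1}f\|_2$. $\square$

Choose self-adjoint generators $h_1,\dots,h_a$ of $\mathcal H$. They define a map $\mathbf h:Y_0\to\mathbb R^a$ with finite fibres.

**5.2 Lemma:** *The image of $\mathcal C$ in $\mathcal E$ is stable under multiplication by $b\circ\mathbf h$, for every $b\in C^\infty(\mathbb R^a)$.*

*Proof:* By (1.4.3), this multiplication corresponds to a bounded operator $B$ on $L^2$. There are polynomials $b_j$ of degree at most $j$ that approximate $b$ on $\mathbf h(Y_0)$ with error $O(j^{-N})$ for every $N$.

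Let $f$ be supported in $\{\ell\le n\}$. By (1.3.1), $f\,b_j(h_1,\dots,h_a)$ is supported in $\{\ell\le n+cj\}$, for a fixed $c$. Hence the $L^2$-norm of $Bf$ outside this set is $O(j^{-N})\|f\|_2$ for every $N$. It follows that $\|\ell^NBf\|_2\ll_Nn^N\|f\|_2$. Summing over shells gives $B\mathcal C\subset\mathcal C$. $\square$

**5.3 Theorem:** *For every connected reductive group over a global function field and every level, $f\mapsto\hat f$ is an isomorphism of Fréchet spaces $\mathcal C\simeq\mathcal E$.*

*Proof:* The map is continuous by **5.1** and injective by (1.4.3). By the open mapping theorem, it remains to prove that it is surjective.

Let $x\in\mathbf h(Y_0)$. Let $R$ be the ring of smooth germs at $x$, with maximal ideal $\mathfrak n$. Let $\Gamma$ be the $R$-module of germs of smooth sections of $V^*$ along the finite set $\mathbf h^{-1}(x)$.

As $\theta$ is finite, Taylor's formula shows that $\mathfrak n\Gamma$ contains all germs vanishing to a sufficiently high order. So $\Gamma/\mathfrak n\Gamma$ has finite dimension, and $\Gamma$ is finitely generated by (5.0.2). Averaging over $\Omega$ is an $R$-linear projection onto the submodule $\Gamma'$ of invariant germs. So $\Gamma'$ is finitely generated too.

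We claim that the $\hat f$, $f\in S$, span $\Gamma'/\mathfrak n\Gamma'$. A linear form on this quotient, composed with the projection, depends only on a finite jet. It is therefore $\langle\cdot,\Psi\rangle$ for some $\Psi\in D(0)$. Here the pairing of **1.5** extends to smooth sections on $Y_0$ through their Taylor series. If the form kills all $\hat f$, then $E(\Psi)=0$. By **3.2**, the class of $\Psi$ in $\bar D(0)$ vanishes. By (1.5.1), the form is then zero on $\Gamma'$. This proves the claim.

By Nakayama's lemma, the $\hat f$ generate $\Gamma'$ over $R$. As $Y_0$ is compact, any $s\in\mathcal E$ can thus be written, above a neighbourhood of $x$, as a finite sum $\sum_i(b_i\circ\mathbf h)\hat f_i$ with $b_i$ smooth and $f_i\in S$. A partition of unity on $\mathbb R^a$ gives such an expression on all of $Y_0$. By **5.2**, $s$ lies in the image of $\mathcal C$. $\square$

**5.4.** The statements **3.3** and **5.3** do not involve the place $v$, but the filtration $(S_r)$ a priori does. Arthur's conjectures predict that $r(y)$ is the norm of half the neutral element of an $\mathfrak{sl}_2$-triple in the dual Lie algebra, independently of $v$. We have not used this.

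For split groups and everywhere unramified functions, Gaitsgory, Lafforgue and Raskin construct a filtration of $S$ by nilpotent orbits from the geometric Langlands correspondence ([GLR1], [GLR2]). We do not compare the two filtrations here.

Our proofs use the rationality of Eisenstein series and the compactness of $Y_0$. They do not settle Lapid's conjecture over number fields.

&nbsp;
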